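# The microscopic limits of the random normal matrix model are quantized conics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all microscopic scaling limits of planar determinantal Coulomb gases at points where the rescaled Laplacian of the potential tends to a positive constant. No symmetry, analyticity or regularity of the droplet is assumed. The only limits with infinitely many particles are the Ginibre, error-function, Fyodorov–Khoruzhenko–Sommers and Bender processes. Under a mild global bound, the local shape of the droplet determines which one occurs. We deduce edge universality for $C^2$ potentials, the conjectures of Ameur, Kang, Makarov and Wennman at cusps and double points, universality for thin bands along smooth curves, and universality of Bender's edge kernel. The main step is a complete description of the nearly invariant subspaces of the Fock space without common zeros.

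## 1. Introduction

Write $z=x+iy$, $dA=dx\,dy/\pi$, $|E|=\int_E dA$ and $\Delta=\partial\bar\partial$. Discs are denoted $B(z,r)$, with $B_r=B(0,r)$. Let $\mathcal P_N$ be the space of polynomials of degree less than $N$.

A *gas* $(V,N)$ is the $N$-point process with density proportional to
$$\prod_{j<k}|z_j-z_k|^2\prod_j e^{-V(z_j)},$$
where $V:\mathbb C\to(-\infty,\infty]$ is Borel and $0<\int(1+|z|)^{2N-2}e^{-V}dA<\infty$. It is determinantal, and its kernel is that of the orthogonal projection of $L^2(dA)$ onto $e^{-V/2}\mathcal P_N$.

The eigenvalues of a random normal matrix with potential $Q_n$ form the gas $(nQ_n,n)$. To zoom in at points $p_n$, put
$$V_n(z)=nQ_n(p_n+r_ne^{i\vartheta_n}z),\qquad r_n\sim(n\Delta Q_n(p_n))^{-1/2}.\tag{1.1}$$
More generally, we consider any sequence of gases $(V_n,N_n)$, with kernels $K_n$, that satisfies the following local condition.

**(L)** For each $R$, $V_n$ is $C^2$ on $B_R$ for large $n$, and $\Delta V_n\to1$ uniformly on $B_R$.

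For a fixed potential $Q$, this holds whenever $p_n\to p$, $Q$ is $C^2$ near $p$ and $\Delta Q(p)>0$. It also holds in the almost-Hermitian and almost-circular regimes.

We write $K_n\to K$ if $c_n(z)\overline{c_n(w)}K_n(z,w)\to K(z,w)$ locally uniformly for some unimodular functions $c_n$. This implies convergence of all correlation functions.

### 1.1 Previous results

- **Bulk.** The limit is the Ginibre kernel (Ameur–Hedenmalm–Makarov [AHM], Berman [Ber]).
- **Regular edge.** Hedenmalm and Wennman [HW] proved universality of the error-function kernel for real-analytic potentials whose droplet has a regular analytic outer boundary curve. Cronvall and Wennman [CW] allowed several analytic boundary curves, and hard edges.
- **General points.** Ameur, Kang and Makarov [AKM] proved that subsequential limits exist and classified the translation invariant ones. Ameur, Kang, Makarov and Wennman [AKMW] conjectured the limits near cusps and double points, for free and hard edges.
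- **Thin droplets.** The kernel of Fyodorov, Khoruzhenko and Sommers [FKS] was established for particular ensembles in [ACV, AB]. Radially symmetric almost-circular ensembles were treated by Ameur–Byun [AB] and Byun–Seo [BS]. Bender [Be] found the corresponding edge limit for the Gaussian potential. Bulk universality for almost-Hermitian gases is the subject of a recent preprint of Ameur [A].
- **Function theory.** Aleman, Baranov, Belov and Hedenmalm [ABBH] proved an ordering theorem for nearly invariant subspaces of Fock-type spaces of zero exponential type. For the classical Fock space they constructed nontrivial infinite-dimensional examples.

### 1.2 Quantized conics

Let $F$ be the Fock space of entire functions with $\|f\|^2=\int|f|^2e^{-|z|^2}dA<\infty$. On $F$ consider the self-adjoint operators
$$X=\tfrac12(z+\partial),\qquad Y=\tfrac1{2i}(z-\partial),\qquad [X,Y]=-\tfrac i2 .$$

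A *conic region* is a set $\Sigma=\{h\le0\}$, where $h(x,y)$ is a convex real polynomial of degree at most 2 that takes a negative value. Thus $\Sigma$ is the plane, a half-plane, a strip, the inside of a parabola, or a filled ellipse. It determines $h$ up to a positive factor.

Let $\hat h=h(X,Y)$, with $xy$ replaced by $\frac12(XY+YX)$. Let $P_\Sigma=\mathbf 1_{(-\infty,0]}(\hat h)$, let $M_\Sigma$ be its range, and let $L_\Sigma$ be the reproducing kernel of $M_\Sigma$. Put
$$K_\Sigma(z,w)=L_\Sigma(z,w)e^{-(|z|^2+|w|^2)/2}.$$

These are familiar kernels. The plane gives the Ginibre kernel $G(z,w)=e^{z\bar w-(|z|^2+|w|^2)/2}$. If $\Sigma=\{x\in I\}$ for an interval $I$, then
$$K_\Sigma(z,w)=\frac{G(z,w)}{\sqrt{2\pi}}\int_{2I}e^{-(z+\bar w-t)^2/2}\,dt.\tag{1.2}$$
This is the error-function kernel for a half-line and the Fyodorov–Khoruzhenko–Sommers kernel for a bounded interval. The parabola $\{y^2\le-2c^3x\}$ gives Bender's kernel, with
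$$K_\Sigma(z,z)=4\sqrt{2\pi}\,c^2e^{\frac43c^6-2y^2}\int_0^\infty e^{4c^3(x+t)}\,|\mathrm{Ai}(2c(z+t)+c^4)|^2\,dt.\tag{1.3}$$
For $|\tau|<1$ and $\beta\in\mathbb C$, the ellipse
$$\mathcal E_m=\{|\bar z-\tau z-\beta|^2\le m(1-|\tau|^2)\}$$
gives an $m$-point elliptic Ginibre ensemble. We set $K_{\mathcal E_0}=0$.

### 1.3 New results

**Theorem 1 (classification).** *Assume* (L). *Every subsequence of $(K_n)$ has a further subsequence that converges to one of the following:*

1. *$K_\Sigma$, where $\Sigma$ is an unbounded conic region;*
2. *$(1-t)K_{\mathcal E_m}+tK_{\mathcal E_{m+1}}$, for some $\tau,\beta$, some integer $m\ge0$ and some $t\in[0,1)$.*

*All these limits occur.*

A space $M$ of entire functions has the *division property* if $f\in M$ and $f(w)=0$ imply $f/(z-w)\in M$. For nonzero closed subspaces of $F$, this means "nearly invariant without common zeros" in the terminology of [ABBH].

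**Theorem 2.** *A closed subspace of $F$ has the division property if and only if it equals $M_\Sigma$ for some conic region $\Sigma$.*

To identify the limit we use the equilibrium measure $\mu_n$. It minimizes $\iint\log\frac1{|z-w|}\,d\mu\,d\mu+\int V_n\,d\mu$ among positive measures of mass $N_n$. Its support $S_n$ is the *droplet*. We need one global condition.

**(G)** Each $V_n$ is lower semicontinuous, and $V_n(z)-N_n\log|z|^2\to\infty$ as $z\to\infty$. On the 1-neighbourhood of $S_n$, $V_n$ is $C^2$ and $\Delta V_n\le C$, with $C$ independent of $n$.

**Theorem 3 (the droplet determines the limit).** *Assume* (L) *and* (G). *Suppose that $\mathbf 1_{S_n}\to\mathbf 1_\Sigma$ in $L^1_{\rm loc}$, where $|\Sigma|=\infty$. Then $\Sigma$ is a conic region up to a null set, and $K_n\to K_\Sigma$.*

Call $Q$ *admissible* if it is lower semicontinuous and $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$.

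**Theorem 4 (universality).** *Rescale as in* (1.1). *In* (a) *and* (b), *$Q_n=Q$ is admissible and $C^2$ near its droplet $S$, and $p\in\partial S$ satisfies $\Delta Q(p)>0$.*

**(a) Regular edge.** *Suppose that near $p$ the set $S$ is one side of a $C^1$ curve. Take $p_n=p$ and let $e^{i\vartheta_n}$ be the outer normal. Then $K_n\to K_{\{x\le0\}}$.*

**(b) Singular points.** *Let $p$ be a cusp or double point in the sense of Sakai* [S2], *and let $T>0$. Let $p_n\to p$ be points of $S$ at distance $Tr_n$ from both boundary arcs. Rotate so that the common tangent is vertical. Then $K_n\to K_{\{|x|\le T\}}$.*

**(c) Thin bands.** *Let $\Gamma$ be a smooth Jordan curve or a line. Let $Q_n=Q+nH$, where $Q$ and $H$ are smooth, $Q+H$ is admissible, $H\ge0$ vanishes exactly on $\Gamma$, and $\Delta H>0$ on $\Gamma$. Suppose that the equilibrium probability measure of $Q$ on $\Gamma$ has a Hölder continuous density $\varrho$ with respect to arclength. Take $p_n=p\in\Gamma$ with $\varrho(p)>0$, and let $e^{i\vartheta_n}$ be a fixed unit normal. Then $K_n\to K_{\{x_-\le x\le x_+\}}$, where $x_\pm$ are given by* (7.1) *and $x_+-x_-=\pi\varrho(p)/\sqrt{\Delta H(p)}$.*

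**(d) The end of a thin band.** *Let $Q_n(\xi+i\eta)=Q_0(\xi)+\eta^2/\varepsilon_n$, where $Q_0$ is smooth, $\inf Q_0''>0$ and $n\varepsilon_n^3\to s\in(0,\infty)$. Define $\gamma$ by $\varrho(t)\sim\gamma\sqrt{b-t}$, where $\varrho$ is the equilibrium density of $Q_0$ on $\mathbb R$ and $b$ is its right endpoint. Let $p_n$ be the rightmost point of the droplet of $Q_n$, and let $\vartheta_n=0$. Then $K_n\to K_{\{y^2\le-\ell x\}}$, where $\ell=\pi^2\gamma^2\sqrt{s/2}$.*

Part (a) assumes nothing about the rest of $\partial S$. If $\Delta Q$ is Hölder continuous near $p$, its geometric hypothesis holds whenever $S$ has positive upper density at $p$, by Caffarelli's theorem [C]. Part (b) is the free boundary conjecture of [AKMW]. Part (c) gives almost-circular universality without radial symmetry. It may overlap with [A], whose text I have not seen, and I claim no novelty for it when $\Gamma$ is a line.

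The last theorem proves, for droplets, the hard-edge conjecture of [AKMW] that motivated [BS].

**Theorem 5.** *In Theorem 4(b), suppose that $\partial S$ is real-analytic apart from finitely many cusps and double points. Confine the gas to $S$ by setting $Q=+\infty$ off $S$. Then, locally uniformly for $z,w$ in the strip $|x|<T$,*
$$K_n(z,w)\to G(z,w)\int_{-2T}^{2T}\frac{e^{-(z+\bar w-\xi)^2/2}}{\int_{-2T}^{2T}e^{-(t-\xi)^2/2}\,dt}\,d\xi .$$

**Method.** The idea of studying a scaling limit through its Hilbert space of entire functions comes from Lubinsky [L], and in the plane from [AKM, CW]. Our starting point is that this space inherits the division property from the polynomials. We show that division forces near invariance under differentiation as well. The commutators of the projection with $X$ and $Y$ then have rank at most two, and the Jacobi identity yields a $2\times2$ differential system that can be solved. This last step resembles Livšic's construction of the discriminant curve of two commuting operators.

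## 2. The model spaces

We identify $F$ with $L^2(\mathbb R)$ by the unitary Bargmann transform
$$f(z)=(2/\pi)^{1/4}\int e^{-t^2+2tz-z^2/2}\psi(t)\,dt .\tag{2.1}$$
Then $X$ is multiplication by $t$ and $Y=\frac i2\frac d{dt}$. In particular $M_{\{x\in I\}}=L^2(I)$, which gives (1.2).

For $s\in\mathbb Z$, let $F_s$ be the space of series $\sum c_kz^k/\sqrt{k!}$ with $\sum(1+k)^s|c_k|^2<\infty$. We use the following standard facts.

- $X$ and $Y$ map $F_s$ boundedly into $F_{s-1}$.
- $\mathscr S=\bigcap F_s$ is the Schwartz space, and $\mathscr S'=\bigcup F_s$.
- $F_1=\{f\in F:zf\in F\}$ corresponds to $\{\psi:\psi,\,t\psi,\,\psi'\in L^2\}$.
- Every $\hat h$ is essentially self-adjoint on $\mathscr S$.
- The rotations $f(z)\mapsto f(e^{i\alpha}z)$ preserve each $F_s$ and the division property. They rotate the pair $(X,Y)$.

The commutation relation gives
$$\|(z-w)f\|^2=\|f\|^2+\|f'-\bar wf\|^2,\qquad f\in F_1.\tag{2.2}$$

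**Ellipses.** Every filled ellipse has the form $\mathcal E_m$, where $m=|\mathcal E_m|$ is real. Put
$$g_{\tau,\beta}=e^{\tau z^2/2+\beta z},\qquad b=(\partial-\tau z-\beta)/\sqrt{1-|\tau|^2}.$$
Then $[b,b^*]=1$ and $bg_{\tau,\beta}=0$, and $\hat h$ is a positive multiple of $b^*b+\frac12-m$. Hence $M_{\mathcal E_m}=g_{\tau,\beta}\mathcal P_{\lfloor m+1/2\rfloor}$.

For integer $m$, it follows that $K_{\mathcal E_m}$ is a kernel of the elliptic Ginibre gas $(|z|^2-\log|g_{\tau,\beta}|^2,\,m)$. The droplet of this gas is $\mathcal E_m$ by the elliptic law; see [AB, Lemma 1.2].

**Parabolas.** The Hardy spaces $H^2_\pm\subset L^2(\mathbb R)$ are the spectral subspaces $\{\pm Y\le0\}$. Let $\theta$ be a real cubic polynomial. Then
$$e^{i\theta(X)}Ye^{-i\theta(X)}=Y+\tfrac12\theta'(X).$$
So the two spaces $e^{i\theta}H^2_\pm$ are $M_\Sigma$ and $M_\Sigma^\perp$ in some order, where $\Sigma$ is the inside of the parabola $y+\frac12\theta'(x)=0$.

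**Lemma 6.** *Let $\Sigma$ be an unbounded conic region.*

(a) *For large integers $m$ there are ellipses $\Sigma_m$ with $|\Sigma_m|=m$ such that $\mathbf 1_{\Sigma_m}\to\mathbf 1_\Sigma$ almost everywhere and $L_{\Sigma_m}\to L_\Sigma$ locally uniformly.*

(b) *$M_\Sigma\cap\mathscr S$ is dense in $M_\Sigma$ and invariant under multiplication by $z$. Moreover, $(M_\Sigma+zM_\Sigma)\cap F=M_\Sigma$.*

*Proof.* (a) Put $h_\varepsilon=h+\varepsilon|z|^2$. The area of the ellipse $\{h_\varepsilon\le0\}$ increases continuously to infinity as $\varepsilon\downarrow0$. Choose $\varepsilon_m$ so that its $dA$-measure is $m$.

We have $\hat h_\varepsilon\to\hat h$ on the common core $\mathscr S$, and hence in the strong resolvent sense [RS, Theorem VIII.25]. So the spectral measures converge weakly. Since $0$ is not an eigenvalue of $\hat h$, we get $P_{\Sigma_m}\to P_\Sigma$ weakly. The kernels therefore converge pointwise, and locally uniformly by Montel's theorem.

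(b) After a rotation, $M_\Sigma$ is $L^2(I)$ or $e^{i\theta}H^2_\pm$. In the first case, let $\widetilde M$ consist of the $\psi\in\mathscr S'$ supported in $\bar I$. In the second, let it consist of those for which $e^{-i\theta}\psi$ has spectrum in the corresponding closed half-line.

The space $\widetilde M$ is invariant under $X$ and $Y$, and $\widetilde M\cap L^2=M_\Sigma$. This proves the invariance and the last assertion. Density follows from the density of test functions in $L^2$ of an open interval. ∎

## 3. Limit spaces

Assume (L). Choose $R_n\to\infty$ so slowly that $R_n^2\sup_{B_{2R_n}}|\Delta V_n-1|\to0$. On $B_{R_n}$, the function $V_n-|z|^2$ is then within $o(1)$ of a harmonic function. Hence there are polynomials $q_n$ such that
$$W_n:=V_n-2\operatorname{Re}q_n\to|z|^2\quad\text{locally uniformly}.$$

Let $E_n=e^{-q_n}\mathcal P_{N_n}$, with norm $\|f\|_n^2=\int|f|^2e^{-W_n}dA$ and reproducing kernel $L_n$. Up to unimodular factors,
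$$K_n(z,w)=L_n(z,w)e^{-(W_n(z)+W_n(w))/2}.$$
By the sub-mean value inequality, the $L_n$ are locally uniformly bounded for large $n$. Pass to a subsequence along which $L_n\to L$ locally uniformly. Let $E$ be the Hilbert space of entire functions with reproducing kernel $L$. We call $E$ a *limit space*.

**Lemma 7.**

(i) *If $f_n\in E_n$, $f_n\to f$ locally uniformly and $\liminf\|f_n\|_n<\infty$, then $f\in E$ and $\|f\|_E\le\liminf\|f_n\|_n$.*

(ii) *Every $f\in E$ is such a limit with $\|f_n\|_n\to\|f\|_E$. In particular $\|f\|\le\|f\|_E$.*

(iii) *If $f\in E$ and $f(w)=0$, then $g=f/(z-w)$ lies in $E$, and $\|g\|_E=\|g\|$.*

*Proof.* (i) We have $f\in E$ with $\|f\|_E\le C$ exactly when the kernel $C^2L(z,w)-f(z)\overline{f(w)}$ is positive semidefinite. This condition passes to limits.

(ii) For a finite sum $f=\sum c_jL(\cdot,w_j)$, take $f_n=\sum c_jL_n(\cdot,w_j)$. Such sums are dense in $E$, so a diagonal argument gives the general case. The inequality is Fatou's lemma.

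(iii) We may assume $f\ne0$. Take $f_n$ as in (ii). By Hurwitz's theorem, $f_n$ has zeros $w_n\to w$. Then $g_n=f_n/(z-w_n)$ lies in $E_n$ and tends to $g$ locally uniformly. For large $R$,
$$\int_{|z|>R}|g_n|^2e^{-W_n}dA\le CR^{-2}.$$
Thus $\|g_n\|_n\to\|g\|$. Now apply (i) and (ii). ∎

Apply (iii) to the elliptic Ginibre gases of Lemma 6(a). It shows that $M_\Sigma$ has the division property when $\Sigma$ is unbounded. For ellipses this is obvious. So the "if" part of Theorem 2 is proved.

## 4. Proof of Theorem 2

Let $M\ne0$ be a closed subspace of $F$ with the division property, and let $P$ be the projection onto it. By repeated division, $M$ has no common zeros. Put
$$D=\{f\in M:zf\in M\}.$$
This is a closed subspace of $F_1$. For every $w$,
$$(z-w)D=\{f\in M:f(w)=0\}\quad\text{has codimension one in }M.\tag{4.1}$$

Suppose first that $m=\dim M<\infty$. Choose a nonzero $f\in M$ vanishing to order at least $m-1$ at $0$, and put $g=f/z^{m-1}$. Then $g\mathcal P_m\subset M$, so $M=g\mathcal P_m$ and $g$ has no zeros. By Hadamard's theorem, a zero-free element of $F$ is a multiple of some $g_{\tau,\beta}$ with $|\tau|<1$. Hence $M=M_{\mathcal E_m}$.

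From now on, $\dim M=\infty$.

### Step 1. If $f\in D$, then $f'\in M$.

Let $f\neq0$, and let $\lambda$ run over its nonzero zeros, with multiplicity. Since $|f|\le Ce^{|z|^2/2}$, Jensen's formula and Lindelöf's theorem [Bo, Theorem 2.10.1] give, for $r\ge1$,
$$\#\{|\lambda|\le r\}\le Cr^2,\qquad\Big|\sum_{|\lambda|\le r}\lambda^{-2}\Big|\le C.\tag{4.2}$$
Consequently $\sum_{|\lambda|\le r}|\lambda|^{-1}\le Cr$ and $\sum_{|\lambda|>r}|\lambda|^{-3}\le C/r$. Hadamard's factorization gives
$$\frac{f'}f=a(z)+\sum_\lambda t_\lambda(z),\qquad t_\lambda(z)=\frac1{z-\lambda}+\frac1\lambda+\frac z{\lambda^2}=\frac{z^2}{\lambda^2(z-\lambda)}.$$
Here $a(z)=k/z+a_0+a_1z$, where $k$ is the order of $f$ at $0$.

For $R\ge1$ let $\chi_R=R^{-1}\int_R^{2R}\mathbf 1_{B_r}\,dr$. This cutoff has Lipschitz constant $1/R$. By the division property, and because $zf\in M$, the finite sum
$$g_R=f\cdot\Big(a+\sum_\lambda\chi_R(\lambda)t_\lambda\Big)$$
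belongs to $M$. As $R\to\infty$, $g_R\to f'$ pointwise. Also
$$g_R=\chi_Rf'+(1-\chi_R)af+s_Rf,\qquad s_R(z)=\sum_\lambda\big(\chi_R(\lambda)-\chi_R(z)\big)t_\lambda(z).$$
We claim that $|s_R(z)|\le C|z|$, uniformly in $R$.

If $|z|\le R/2$, only zeros with $|\lambda|>R$ contribute. For these, $|t_\lambda|\le2|z|^2/|\lambda|^3$. So $|s_R|\le C|z|^2/R\le C|z|$.

Now let $|z|>R/2$. Zeros with $|\lambda|>4R$ contribute only if $|z|\le2R$, and are estimated in the same way. For $|\lambda|\le4R$ we treat the three terms of $t_\lambda$ separately.

- The terms $1/(z-\lambda)$ contribute at most $R^{-1}\#\{|\lambda|\le4R\}\le CR$, by the Lipschitz bound.
- The terms $1/\lambda$ contribute at most $CR$.
- The terms $z/\lambda^2$ contribute at most $C|z|$, by (4.2), since $\chi_R$ is an average of indicators of discs.

This proves the claim. Thus $|g_R|\le|f'|+C(1+|z|)|f|$. Since $f\in F_1$, dominated convergence gives $g_R\to f'$ in $F$. Hence $f'\in M$.

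### Step 2. We may assume that $D$ is dense in $M$.

Let $M_0$ be the closure of $M\cap F_1$. It contains every entire quotient $f/(z-w)$ with $f\in M$. So it is infinite-dimensional and has the division property.

Choose $g\in M_0$ with $g(0)=1$. For $f\in M$ we have $f-f(0)g\in zM_0$, so $M\subset M_0+zM_0$. If $M_0=M_\Sigma$, then Lemma 6(b) gives $M=M_\Sigma$. We may therefore replace $M$ by $M_0$, and assume that $M\cap F_1$ is dense in $M$.

Suppose that a nonzero $f\in M\cap F_1$ has zeros $\lambda\to\infty$. Then $f_\lambda=\lambda f/(\lambda-z)$ lies in $D$. The difference $f_\lambda-f=zf/(\lambda-z)$ has norm at most $\|zf\|$, by (2.2), and tends to $0$ pointwise. So $f_\lambda\to f$ weakly, and $f\in\overline D$.

Now let $f$ be any nonzero element of $M\cap F_1$. The entire functions $g$ with $g/f$ rational form a space of countable dimension, whereas $D$ is an infinite-dimensional Hilbert space. So there is $g\in D$ with $g/f$ transcendental. By Picard's theorem, $f+\varepsilon g$ has infinitely many zeros for all but at most two values $\varepsilon\ne0$. Hence $f\in\overline D$, and $D$ is dense in $M$.

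By Step 1, $X$ and $Y$ map $D$ into $M$. They are symmetric and $D$ is dense in $M$, so they also map $M^\perp\cap F_1$ into $M^\perp$. Therefore
$$[X,P]f=[Y,P]f=0\qquad\text{for }f\in D+(M^\perp\cap F_1).\tag{4.3}$$

### Step 3. The spaces $M_\pm=\overline{(X\pm i)D}$ have codimension at most one in $M$.

For $0<\varepsilon\le1$ put $A_\varepsilon=X+i\varepsilon Y\pm i$. For $g\in F_1$,
$$\|A_\varepsilon g\|^2=\|Xg\|^2+\|(\varepsilon Y\pm1)g\|^2+\tfrac\varepsilon2\|g\|^2.\tag{4.4}$$
Give $D$ the norm of $F_1$. Then $A_\varepsilon:D\to M$ is a norm-continuous family of injective operators with closed range. The semi-Fredholm index is constant along such a family [K, Theorem IV.5.17]. Since $A_1=z\pm i$, (4.1) shows that $A_\varepsilon D$ has codimension one for every $\varepsilon$.

Suppose that $M_\pm$ has codimension at least two. By density, $D$ contains a two-dimensional subspace $D_0$ with $D_0\cap M_\pm=0$. For each $\varepsilon$ there is a unit vector $f\in D_0$ of the form $f=A_\varepsilon g$ with $g\in D$.

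In $\mathscr S'$ we have $A_\varepsilon Yg=Yf-\frac i2g$, and the right side lies in $F$. A dilation of $\mathbb R$ preserves $F_1$ and turns $X+i\varepsilon Y$ into $\sqrt\varepsilon\,z$. Hence $Yg\in F_1$, and (4.4) applies to $Yg$. We obtain
$$\sqrt{\varepsilon/2}\,\|Yg\|\le\|Yf\|+\tfrac12\|g\|,\qquad\|g\|\le\|(X\pm i)g\|\le1+\varepsilon\|Yg\|.$$
Since $Y$ is bounded on $D_0$, it follows that $\varepsilon\|Yg\|=O(\sqrt\varepsilon)$. Thus $\operatorname{dist}(f,M_\pm)\to0$ as $\varepsilon\to0$. This is impossible, because the unit sphere of $D_0$ is compact and disjoint from $M_\pm$.

### Step 4. A differential system.

The unitary operator $U=(X+i)(X-i)^{-1}$ maps $M_-$ onto $M_+$. Let $p_\pm$ be the projections onto $M\ominus M_\pm$, which have rank at most one. Then
$$U^*PU-P=U^*p_+U-p_-,\qquad 2i[X,P]=(X+i)(U^*PU-P)(X-i).\tag{4.5}$$
The second identity holds between maps $\mathscr S\to\mathscr S'$. Note that $X\pm i$ are bijections of both $\mathscr S$ and $\mathscr S'$.

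Put $C_1=i[X,P]$ and $C_2=i[Y,P]$. By (4.5), the Hermitian form of $C_1$ has at most one positive and at most one negative square. Applying this to the rotations of $M$ gives the same statement for every real combination of $C_1$ and $C_2$.

Let the row vector $\Phi=(\varphi_1,\dots,\varphi_d)$ be a basis of $\operatorname{ran}C_1+\operatorname{ran}C_2\subset\mathscr S'$. The map $\Phi^*f=(\langle f,\varphi_k\rangle)_k$ sends $\mathscr S$ onto $\mathbb C^d$, and
$$C_j=\Phi\sigma_j\Phi^*$$
for Hermitian matrices $\sigma_1,\sigma_2$ with no common kernel. Every real combination of them has at most one positive and at most one negative eigenvalue.

The matrix $\sigma_1+i\sigma_2$ is invertible. Indeed, $C_1+iC_2=i[z,P]$. If $f\in\mathscr S$ and $[z,P]f=0$, then $zPf=Pzf\in M$. So $Pf\in D$ and $f-Pf\in M^\perp\cap F_1$. By (4.3), $C_1f=C_2f=0$, and hence $\Phi^*f=0$.

The polynomial $\det(\sigma_1+s\sigma_2)$ is therefore nonzero for some real $s$. It follows that $d\le2$.

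Since $[X,Y]$ is scalar, the Jacobi identity gives $[X,C_2]=[Y,C_1]$. That is,
$$(X\Phi\sigma_2-Y\Phi\sigma_1)\Phi^*=\Phi(\sigma_2\Phi^*X-\sigma_1\Phi^*Y).$$
As $\Phi^*$ is onto, there is a constant matrix $B$ such that
$$X\Phi\sigma_2-Y\Phi\sigma_1=\Phi B.\tag{4.6}$$

### Step 5. Solving the system.

Let $r$ be the least rank of $s_1\sigma_1+s_2\sigma_2$ over real $(s_1,s_2)\ne0$. After a rotation, $\sigma_1$ has rank $r$. If $r\ge1$, then necessarily $d=2$.

**Case $r=0$.** By (4.5), $P$ commutes with $U$. So $M=L^2(I)$ for a measurable set $I\subset\mathbb R$.

Suppose that $I$ has positive measure on both sides of a point $c$. Choose a compactly supported $\psi\in L^2(I)$ with
$$\int_{\mathbb R}\psi e^{-t^2}dt=0,\qquad\int_{-\infty}^c\psi e^{-t^2}dt\ne0.$$
Its Bargmann transform vanishes at $0$. Since $z$ acts as $t-\frac12\frac d{dt}$, the quotient by $z$ corresponds to
$$-2e^{t^2}\int_{-\infty}^t\psi(s)e^{-s^2}ds.$$
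This function belongs to $L^2(I)$ and is nonzero near $c$. So $I$ contains almost all of a neighbourhood of $c$. Hence $I$ is an interval up to a null set, and $M=M_{\{x\in I\}}$.

**Case $r=1$.** A difference of two rank-one projections has trace zero, so it cannot have rank one. By (4.5), exactly one of $p_\pm$ vanishes. Hence $U^*M\subsetneq M$ or $UM\subsetneq M$.

The Beurling–Helson theorem on simply invariant subspaces [He], transferred to the line, gives $M=qH^2_\pm$ with $|q|=1$ almost everywhere. For either sign, the range of $U^*PU-P$ is spanned by $q/(t+i)$. So $\operatorname{ran}C_1=\mathbb Cq$. Taking $\varphi_1=q$, we have
$$\sigma_1=\begin{pmatrix}c&0\\0&0\end{pmatrix},\qquad\sigma_2=\begin{pmatrix}\alpha&b\\\bar b&\delta\end{pmatrix},\qquad c\ne0 .$$
The signature condition says that $\det(s\sigma_1+\sigma_2)\le0$ for all real $s$. This forces $\delta=0$. Then $b\neq0$, since there is no common kernel. The two columns of (4.6) read
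$$t(\alpha q+\bar b\varphi_2)-\tfrac{ic}2q'=B_{11}q+B_{21}\varphi_2,\qquad btq=B_{12}q+B_{22}\varphi_2 .$$
The second equation shows that $B_{22}\ne0$, and that $\varphi_2/q$ is a polynomial of degree one. The first then shows that $q'/q$ is a polynomial of degree two. Since $|q|=1$, we get $q=e^{i\theta}$ with $\theta$ a real cubic. By Section 2, $M$ is $M_\Sigma$ or $M_\Sigma^\perp$ for a parabolic region $\Sigma$.

Suppose that $M=M_\Sigma^\perp$. Then $M$ and $M^\perp$ both have the division property. Let $f\in\mathscr S$ satisfy the single condition $(Pzf)(0)=0$. Both components of $zf$ vanish at $0$, and dividing them by $z$ shows that $Pf=(Pzf)/z$. Thus $[z,P]$ has rank at most one. This contradicts the invertibility of the $2\times2$ matrix $\sigma_1+i\sigma_2$. Hence $M=M_\Sigma$.

**Case $r=2$.** We show that this cannot occur. The quadratic form $e(x,y)=\det(x\sigma_2-y\sigma_1)$ is now definite. Apply to (4.6) the operation
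$$\Psi\mapsto X\Psi\operatorname{adj}\sigma_2-Y\Psi\operatorname{adj}\sigma_1.$$
The adjugate is linear on $2\times2$ matrices, so
$$\hat e\,\Phi=X\Phi B_1+Y\Phi B_2+\Phi B_0$$
for constant matrices $B_j$. The operator $\hat e$ is a nonzero multiple of a harmonic oscillator, so $\hat e\varphi\in F_{s-1}$ implies $\varphi\in F_{s+1}$. By iteration, $\varphi_1,\varphi_2\in\mathscr S$.

It follows that $zPf=Pzf+[z,P]f\in F$ for $f\in\mathscr S$. So $M^\perp\cap F_1$ contains $(1-P)\mathscr S$ and is dense in $M^\perp$.

The identity $i[X,P]=\Phi\sigma_1\Phi^*$ extends by continuity to $F_1$, and its right side is bounded on $F$. By (4.3) it vanishes on a dense subspace of $F$. So $\sigma_1=0$, a contradiction. Theorem 2 is proved. ∎

## 5. Proof of Theorem 1

Let $E$ be a limit space. By Lemma 7(ii), the inclusion $J:E\to F$ is a contraction. The operator $\Pi=JJ^*$ on $F$ has kernel $L$ and range in $E$, and $0\le\Pi\le1$.

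Put $M=\ker(1-\Pi)\subset E$. If $g\in E$ and $\|g\|_E=\|g\|$, then $J^*Jg=g$, so $g\in M$. Lemma 7(iii) therefore gives
$$f\in E,\ f(w)=0\quad\Longrightarrow\quad f/(z-w)\in M.\tag{5.1}$$
In particular, Theorem 2 applies to $M$.

If $M=0$, then nonzero elements of $E$ have no zeros. So $E\subset\mathbb Cg_{\tau,\beta}$ for some $\tau,\beta$, and we are in case 2 with $m=0$.

If $M\neq0$, choose $g\in M$ with $g(0)=1$. Applying (5.1) to $f-f(0)g$ gives $E\subset(M+zM)\cap F$. There are two possibilities.

- If $M=M_\Sigma$ with $\Sigma$ unbounded, Lemma 6(b) gives $E=M$. Hence $\Pi=P_\Sigma$, which is case 1.
- If $M=g_{\tau,\beta}\mathcal P_m$, then $\Pi$ is the identity on $M$ and has range in $g_{\tau,\beta}\mathcal P_{m+1}$. This is case 2.

It remains to realize these limits. Case 1 occurs by Lemma 6(a). For case 2 take $N_n=m+1$ and
$$e^{-V_n}=|g_{\tau,\beta}|^2e^{-|z|^2}+s\,n^{-2m}\mathbf 1_{B(n,1)},\qquad s>0.$$
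The squared norm of $p=a_mz^m+\cdots$ tends to $\|pg_{\tau,\beta}\|^2+s|a_m|^2$. The extra term changes only the norm of the last orthogonal polynomial, and varying $s$ gives every $t\in(0,1)$. Letting $s\to\infty$ slowly with $n$ gives $t=0$. ∎

## 6. Proof of Theorem 3

We use the following facts from potential theory [ST, HM]. There is a constant $c_n$ such that
$$\check V_n(z)=c_n+\int\log|z-w|^2\,d\mu_n(w)$$
satisfies $\check V_n\le V_n$ quasi-everywhere and $\check V_n\ge V_n$ on $S_n$. Under (G), $d\mu_n=\Delta V_n\mathbf 1_{S_n}dA$. So $\check V_n$ is continuous, and $u_n:=V_n-\check V_n$ vanishes on $S_n$.

We also use the *domination principle* [ST, Theorem II.3.2]. Let $\mu,\nu$ be compactly supported positive measures, with $\mu$ of finite energy and $\nu(\mathbb C)\le\mu(\mathbb C)$. If
$$\int\log|z-w|^2d\nu(w)\le c+\int\log|z-w|^2d\mu(w)$$
holds $\mu$-almost everywhere, then it holds everywhere.

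**Lemma 8.** *Under the hypotheses of Theorem 3, $\Sigma$ is a conic region up to a null set. Moreover $u_n\to u_\Sigma$ locally uniformly, where $u_\Sigma$ is the unique continuous function that vanishes on $\Sigma$ and satisfies $\Delta u_\Sigma=1-\mathbf 1_\Sigma$.*

*Proof.* On each disc, for large $n$, we have $u_n\ge0$ and $0\le\Delta u_n\le2$. Also $u_n$ vanishes somewhere in a fixed disc. Harnack's inequality and interior estimates give subsequential locally uniform limits $u\ge0$.

Any such limit satisfies $\Delta u=1-\mathbf 1_\Sigma$, and $u=0$ almost everywhere on $\Sigma$. Since $u\in W^{2,2}_{\rm loc}$, we have $\Delta u=0$ almost everywhere on $\{u=0\}$. So $\Sigma=\{u=0\}$ up to a null set, and $\Delta u=\mathbf 1_{\{u>0\}}$.

Thus $u$ is a global solution of the obstacle problem. Such solutions are convex [C], so the zero set of $u$ has interior. By Sakai's classification ([S1]; see also [EFW]), the zero set of a planar global solution is a conic region whenever it has interior.

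Finally, two candidates for $u_\Sigma$ differ by a harmonic function that vanishes on an open set. This proves uniqueness, and hence convergence of the whole sequence. ∎

By Lemma 6(a), $u_\Sigma$ exists for every unbounded conic region. For a strip it equals $2\operatorname{dist}(z,\Sigma)^2$. Theorem 3 follows from Lemma 8 and the next statement.

**Proposition 9.** *Assume* (L) *and* (G). *Let $\Sigma$ be an unbounded conic region, and suppose that there is a constant $C_0$ such that*
$$\limsup_{n\to\infty}\ \sup_{B_R}|u_n-u_\Sigma|\le C_0\qquad\text{for every }R.$$
*Then $K_n\to K_\Sigma$.*

*Proof.* Put $\phi_n=\check V_n-2\operatorname{Re}q_n$ and $\phi=|z|^2-u_\Sigma$. Choose $R_n\to\infty$ so slowly that $|\phi_n-\phi|\le C_0+1$ on $B_{2R_n}$ for large $n$. We show that every limit space satisfies
$$\{f\text{ entire}:(1+|z|)^6|f|^2e^{-\phi}\in L^\infty\}\subset E\subset\{f\text{ entire}:|f|^2e^{-\phi}\in L^\infty\}.\tag{6.1}$$

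*The second inclusion.* Let $p\in\mathcal P_{N_n}$ with $\int|p|^2e^{-V_n}dA=1$, and let $z_0\in S_n$. By (G), the function $|p|^2e^{-V_n+C|z-z_0|^2}$ is subharmonic on $B(z_0,1)$. Hence $\log|p|^2\le C+\check V_n$ on $S_n$. By domination this holds everywhere. So $L_n(z,z)\le e^{C+\phi_n(z)}$, and the inclusion follows on passing to the limit.

*The first inclusion.* We have $\Delta\phi=\mathbf 1_\Sigma$. Comparing circular means of $\phi_n$ and $\phi$ by Jensen's formula gives, for fixed $R$ and large $n$,
$$\mu_n(B_{eR})\ge|\Sigma\cap B_R|-C_0-1.$$
So there are measures $\nu_n\le\mu_n$ of mass 2 supported in a fixed disc. Their densities are uniformly bounded. Therefore, uniformly in $z$ and $n$,
$$\rho_n(z):=\int\log|z-w|^2d\nu_n(w)=2\log(1+|z|^2)+O(1).$$

Hörmander's theorem [Hö, Theorem 4.4.2] states that for subharmonic $\varphi$, the equation $\bar\partial v=\omega$ has a solution with
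$$\int|v|^2e^{-\varphi}(1+|z|^2)^{-2}dA\le\int|\omega|^2e^{-\varphi}dA.$$
Let $f$ belong to the left side of (6.1). Apply the theorem with the subharmonic weight $\varphi=\phi_n-\rho_n$ and with $\omega=f\bar\partial\chi_{R_n}$. The solution $v_n$ satisfies
$$\int|v_n|^2e^{-\phi_n}dA\le C\int|f\bar\partial\chi_{R_n}|^2(1+|z|^2)^2e^{-\phi_n}dA\le CR_n^{-2}.$$

So the functions $f_n=\chi_{R_n}f-v_n$ are entire, tend to $f$ locally uniformly, and satisfy $\int|f_n|^2e^{-\phi_n}dA\le C$. Since $\check V_n=N_n\log|z|^2+O(1)$ at infinity, this integrability forces $f_ne^{q_n}\in\mathcal P_{N_n}$. Since $\phi_n\le W_n$ almost everywhere, we also have $\|f_n\|_n\le C$. Lemma 7(i) gives $f\in E$. This proves (6.1).

*Conclusion.* By Lemma 8, the elliptic Ginibre gases of Lemma 6(a) also satisfy the hypotheses of the proposition. So (6.1) holds with $M_\Sigma$ in place of $E$.

If $f\in M_\Sigma\cap\mathscr S$, then $f$ and $z^3f$ lie in $M_\Sigma$. Hence $f$ belongs to the left side of (6.1), and so to $E$. Thus $E$ is infinite-dimensional. By Section 5, $L=L_{\Sigma'}$ for some unbounded conic region $\Sigma'$.

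By density, $M_\Sigma\subset M_{\Sigma'}$. Both spaces satisfy (6.1), so the same argument gives the reverse inclusion. Every subsequential limit of $L_n$ is therefore $L_\Sigma$. ∎

## 7. Proof of Theorem 4

**(a) and (b).** Conditions (L) and (G) hold because $\Delta Q$ is continuous near the compact set $S$. In (a), the rescaled droplets converge to $\{x\le0\}$, so Theorem 3 applies.

In (b), near $p$ the droplet is the region between two $C^{1,1/2}$ graphs over the common tangent. The graphs lie on one side of $p$ for a cusp, and on both sides for a double point. They have analytic parametrizations, so their gap at distance $d$ from $p$ is comparable to $d^\kappa$ for some $\kappa>1$.

Thus $|p_n-p|\asymp r_n^{1/\kappa}$, and the slopes of the graphs near $p_n$ are $O(r_n^{1/(2\kappa)})$. In the disc $|z|\le2\log^2n$, the rescaled boundary is therefore within $o(1)$ of the lines $x=\pm T$. Theorem 3 applies with $\Sigma=\{|x|\le T\}$.

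**(c).** Let
$$v(\zeta)=c+\int_\Gamma\log|\zeta-\eta|^2\varrho(\eta)\,|d\eta|,$$
with $c$ chosen so that $v\le Q$ on $\Gamma$, with equality on $\operatorname{supp}\varrho$. By the Plemelj–Privalov theorem, $v$ is $C^1$ up to $\Gamma$ from each side.

Let $\mathbf n$ be the chosen normal at $p$. Write $\partial_{\mathbf n}^\pm$ for the derivative in direction $\mathbf n$, taken from the side into which $\pm\mathbf n$ points. Put
$$x_\pm=\frac{\partial_{\mathbf n}^\pm(v-Q)(p)}{4\sqrt{\Delta H(p)}}.\tag{7.1}$$
The normal derivative of $v$ jumps by $4\pi\varrho(p)$, which gives the stated width.

Let $\check Q_n$ be the analogue of $\check V_n$ for the potential $Q_n$ and mass one. Since $Q_n=v$ on $\operatorname{supp}\varrho$, domination gives $\check Q_n\le v$. So the droplets of $Q_n$ lie in the fixed compact set $\{Q+H\le v\}$. Conditions (L) and (G) follow, with $r_n=1/(n\sqrt{\Delta H(p)})$.

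On this compact set, $H\ge c\operatorname{dist}(\cdot,\Gamma)^2$ with $c>0$. Therefore
$$v-Q\le C\operatorname{dist}(\cdot,\Gamma)\le nH+C'/n$$
there. So $v-C'/n\le Q_n=\check Q_n$ on the droplet. By domination, $v-C'/n\le\check Q_n$ everywhere.

It follows that $u_n$ differs by at most $C'$ from $(n^2H+n(Q-v))(p+r_n\mathbf nz)$. This function converges locally uniformly to the function equal to $2x^2-4x_\pm x$ for $\pm x\ge0$. The limit differs from $2\operatorname{dist}(x,[x_-,x_+])^2$ by a bounded function. Proposition 9 applies.

**(d).** We compute the droplet using the characteristics of the complex Burgers equation, a device familiar from free probability; compare [HH].

Write $\varepsilon=\varepsilon_n$. Let $\xi_\varepsilon(t)$ be the inverse of $\xi\mapsto\xi+\frac\varepsilon2Q_0'(\xi)$, and define $w_\varepsilon$ by $w_\varepsilon'=Q_0'\circ\xi_\varepsilon$ and $w_\varepsilon(0)=Q_0(0)$. These potentials are uniformly convex and tend to $Q_0$ in $C^\infty_{\rm loc}$. By the standard formula for convex potentials on $\mathbb R$ [ST], their equilibrium densities are
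$$\varrho_\varepsilon(t)=\frac{\sqrt{(b_\varepsilon-t)(t-a_\varepsilon)}}{2\pi^2}\int_{a_\varepsilon}^{b_\varepsilon}\frac{w_\varepsilon'(t)-w_\varepsilon'(t')}{t-t'}\,\frac{dt'}{\sqrt{(b_\varepsilon-t')(t'-a_\varepsilon)}},$$
and the endpoints converge as $\varepsilon\to0$. In particular, $\varrho_\varepsilon(t)/\sqrt{b_\varepsilon-t}\to\gamma>0$ as $\varepsilon\to0$ and $t\to b$.

We claim that the droplet of $Q_n$ is
$$S=\{\xi_\varepsilon(t)+i\eta:\ a_\varepsilon\le t\le b_\varepsilon,\ |\eta|\le\pi\varepsilon\varrho_\varepsilon(t)\}.$$
Let $g(\omega)=\int\varrho_\varepsilon(t)(\omega-t)^{-1}dt$ and $\Psi(\omega)=\omega-\varepsilon g(\omega)$. On the support,
$$g(t\pm i0)=\tfrac12w_\varepsilon'(t)\mp i\pi\varrho_\varepsilon(t),\qquad\Psi(t\pm i0)=\xi_\varepsilon(t)\pm i\pi\varepsilon\varrho_\varepsilon(t).$$
On the rest of $\mathbb R$, $\Psi$ is real and increasing. By the argument principle, $\Psi$ maps $\mathbb C\setminus[a_\varepsilon,b_\varepsilon]$ conformally onto $\mathbb C\setminus S$.

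Define $\mathcal C=g\circ\Psi^{-1}$ off $S$, and $\mathcal C=\partial Q_n=\frac12Q_0'(\xi)-i\eta/\varepsilon$ on $S$. The two definitions agree on $\partial S$, and $\mathcal C(\zeta)\sim1/\zeta$ at infinity. So $\mathcal C$ is the Cauchy transform of $d\mu=\Delta Q_n\mathbf 1_SdA$, and $\mu$ has mass one.

The function $u=Q_n-\int\log|\cdot-w|^2d\mu(w)$ satisfies $\partial u=\partial Q_n-\mathcal C$. Hence:

- $u$ is constant on $S$;
- off $S$, $u_\eta=\frac2\varepsilon\operatorname{Im}\Psi^{-1}$ has the sign of $\eta$;
- on each real ray outside $S$, $u_\xi=Q_0'-2\mathcal C$ is increasing and vanishes at the endpoint.

So $u$ attains its minimum on $S$. These are the variational conditions that characterize the equilibrium measure, which proves the claim.

Take $r_n=\sqrt{2\varepsilon/n}$. Then $\Delta V_n=1+\frac\varepsilon2Q_0''$, so (L) and (G) hold. Near the origin, the rescaled droplet is
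$$\{y^2\le-(1+o(1))\,\pi^2\gamma^2\varepsilon^2r_n^{-1}x\}.$$
Since $\varepsilon^2/r_n\to\sqrt{s/2}$, Theorem 3 applies. ∎

For $Q_0=\xi^2/2$ and $\varepsilon_n=2c^2n^{-1/3}$ we get $\ell=2c^3$. Comparison with Bender's theorem, in the form given in [AB], yields (1.3).

## 8. Proof of Theorem 5

Keep the notation $S_n,W_n,E_n,\phi_n,\phi$ for the unconfined gas, with $\Sigma=\{|x|\le T\}$. The confined gas corresponds to the norm on $E_n$ given by
$$\|f\|_{n,*}^2=\int_{S_n}|f|^2e^{-W_n}dA=\int_{S_n}|f|^2e^{-\phi_n}dA.$$
Let $f\in E_n$ with $\|f\|_{n,*}=1$, and put $\omega=\log|f|^2-\phi_n$.

*A global bound.* By domination, $\omega$ attains its maximum over $\mathbb C$ at some $z_0\in S_n$. Since $0\le\Delta\phi_n\le C$, on $B(z_0,1)$ the function $e^\omega$ is comparable to the squared modulus of a holomorphic function. Cauchy's estimate then gives $e^\omega\ge ce^{\omega(z_0)}$ on $B(z_0,\delta)$, with $c,\delta>0$ independent of $n$.

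The singular points have finite order of tangency, so $|S_n\cap B(z_0,\delta)|\ge n^{-k}$ for some fixed $k$ and large $n$. Hence $\omega\le C\log n$ on $\mathbb C$.

*A local bound.* Put $R=\log^2n$. By the proof of Theorem 4(b), within $B_{2R}$ we have
$$\{|x|\le T/2\}\subset S_n\subset\{|x|\le2T\}.$$
The sub-mean value inequality gives $\omega\le C$ on $i\mathbb R\cap B_R$. On each half of $B_R\setminus i\mathbb R$, the function $\omega+C(2T-|x|)_+^2$ is subharmonic. The semicircle has harmonic measure $O(|z|/R)$ from $z$. Therefore
$$\omega(z)\le C+C|z|/\log n\qquad\text{on }B_R.$$

*The limit space.* These bounds show that the confined reproducing kernels form a normal family. They also show that every element of a limit space $E_*$ satisfies $|f|^2\le C_fe^\phi$. The proof of Lemma 7 applies to $E_*$, with the Fock norm replaced by
$$\|f\|_\Sigma^2=\int_\Sigma|f|^2e^{-|z|^2}dA.$$

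Let $f\in E_*$. Since $\phi=|z|^2-2(|x|-T)_+^2$, we have $|e^{z^2/2}f(z)|\le Ce^{2T|x|}$. Since $\|f\|_\Sigma<\infty$, the function $e^{z^2/2}f$ is square integrable on some vertical line. The Paley–Wiener theorem gives
$$f(z)=e^{-z^2/2}\int_{-T}^Te^{2tz}\psi(t)\,dt,\qquad\psi\in L^2(-T,T).$$
By (2.1), $E_*\subset M_\Sigma$.

Conversely, $\|\cdot\|_{n,*}\le\|\cdot\|_n$. So Theorem 4(b) and Lemma 7(i),(ii) give $M_\Sigma\subset E_*$, with $\|f\|_{E_*}\le\|f\|$.

If $f\in M_\Sigma\cap\mathscr S$, then $zf\in E_*$, and Lemma 7(iii) gives $\|f\|_{E_*}=\|f\|_\Sigma$. Both norms are dominated by the Fock norm, so by density they agree on $M_\Sigma$. By Plancherel's theorem,
$$\|f\|_\Sigma^2=\int_{-T}^T|\psi(t)|^2m(t)\,dt,\qquad m(t)=\int_{-T}^Te^{4tx-2x^2}dx.$$
The reproducing kernel of $E_*$ is therefore
$$e^{-(z^2+\bar w^2)/2}\int_{-T}^T\frac{e^{2t(z+\bar w)}}{m(t)}\,dt.$$
Completing the squares and putting $\xi=2t$ gives the stated formula. ∎
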